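\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fQ}{\mathfrak{Q}}
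\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\Qb}{\overline{Q}}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\title{Stable maps to Grassmannians, stable quotients\\ and exceptional collections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Stable maps and stable quotients give the same enumerative invariants of the Grassmannian $\G(k,r)$, although for $k>1$ there is in general no contraction from the first moduli space to the second. We join the two spaces by a chain of moduli stacks whose stability conditions are sets of partitions. For all $k$, $r$ and all genera, we compute the change of the derived category at every step. If $2k\leq r+2$, which holds for every Grassmannian up to duality, this decomposes the category of perfect complexes on the space of stable maps into categories of stable quotients, with explicit multiplicities. In genus zero we obtain the embedding predicted by Kawamata whenever the canonical class of the space of stable maps dominates that of the space of stable quotients. We also prove that $\Mb_{0,n}(\G(k,r),d)$ has a full exceptional collection for all $k$, $r$, $d$ and all $n\geq 1$.
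\end{abstract}

\tableofcontents

\section{Introduction}

A family of maps from curves to a Grassmannian can degenerate by growing rational tails or by acquiring base points. The first choice leads to stable maps and the second to stable quotients. Marian, Oprea and Pandharipande \cite{mop} proved that both give the same invariants, and Manolache \cite{man} explained this by a correspondence carrying a virtual class. In this paper we lift this equality of numbers to derived categories. To do so we trade tails for base points one splitting type at a time.

We work over $\C$. We fix $0<k<r$ and write $\G=\G(k,r)$ for the Grassmannian of $k$-planes in $\C^r$.

\subsection{Stable maps and stable quotients}

\paragraph{Quasi-maps.} Let $(C,p_1,\dots,p_n)$ be a prestable curve of genus $g$. A \emph{quasi-map} of degree $d$ is a vector bundle $S$ on $C$ of rank $k$ and degree $-d$, with a map $S\to\cO_C^{\oplus r}$ which is the inclusion of a subbundle away from finitely many points. These \emph{base points} must be distinct from the nodes and from the $p_i$.

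We always give the stack of quasi-maps its natural derived structure. It is open in the derived space of sections of $(S^\vee)^{\oplus r}$ over the smooth stack of pointed curves with a vector bundle. This derived structure induces the usual obstruction theories and virtual classes (see \cite{stv,kmmp}). In genus zero $H^1(S^\vee)=0$, and the stack is smooth and classical.

\paragraph{The two compactifications.} Suppose that $2g-2+n\geq0$. Consider the quasi-maps which have positive degree on each component where $\omega_C(\sum p_i)$ does not. Those without base points form $\Mb_{g,n}(\G,d)$, and those without rational tails form $\Qb_{g,n}(\G,d)$.

\paragraph{A common target.} For $k=1$ there is a contraction $\Mb_{g,n}(\G,d)\to\Qb_{g,n}(\G,d)$. For $k>1$ it does not exist in general, because the splitting type of $S$ on a tail can jump \cite{man,pr}. However, the Pl\"ucker embedding, the contraction of tails and the evaluation maps send both spaces to
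\[
B=\Qb_{g,n}\big(\pp(\wedge^k\C^r),d\big)\times\G^n .
\]
We denote both morphisms by $c$.

\subsection{Stability conditions given by partitions}

A base point determines a partition with at most $k$ parts, namely the type of the torsion of $\cO^{\oplus r}/S$. So does an irreducible rational tail, through the splitting type of $S$. For suitable sets $\Lambda$ of partitions we define a stack $Q^\Lambda$ by allowing the base points whose type is in $\Lambda$ and the tails whose type is not. Adding one partition at a time gives a chain of open immersions
\[
\xymatrix@C=1.2em@R=1.4em{&\fQ_1&&\cdots&&\fQ_l\\
\Mb_{g,n}(\G,d)\ar[ur]&&Q^{\Lambda_1}\ar[ul]\ar[ur]&&Q^{\Lambda_{l-1}}\ar[ul]\ar[ur]&&\Qb_{g,n}(\G,d).\ar[ul]}
\]
The step belonging to $\lambda=(\lambda_1\geq\dots\geq\lambda_k\geq0)$ is controlled by the integer
\begin{equation}\label{kappa}
\kappa(\lambda)=|\lambda|^2+(r-k)|\lambda|+(r-2k)\sum_{a=1}^k\binom{\lambda_a}{2}-2 .
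\end{equation}
Write $\Perf$ for the category of perfect complexes. We prove the following.

\begin{enumerate}
\item For all $k$ and $r$, at each step one of the two categories embeds in the other with an explicit semiorthogonal complement. The direction is given by the sign of $\kappa(\lambda)$ (Theorem \ref{wall}).

\item Suppose that $d\geq1$ and
\begin{equation}\label{hyp}
(r-2k+2)\,d^2+rd\geq4,
\end{equation}
which is automatic if $2k\leq r+2$. Then there is a fully faithful functor
\[
\Phi:\Perf\Qb_{g,n}(\G,d)\longrightarrow\Perf\Mb_{g,n}(\G,d)
\]
which is linear over $\Perf B$ and sends $\cO$ to $\cO$. Its complement is built from the stacks $\Qb_{g,n+m}(\G,d')$ with $d'<d$, modulo permutations of the new markings (Theorem \ref{final}).

\item In genus zero, if the canonical class of $\Mb_{0,n}(\G,d)$ dominates that of $\Qb_{0,n}(\G,d)$, then (\ref{hyp}) holds (Proposition \ref{sharp}). Thus $\Phi$ exists in every case in which Kawamata's conjecture \cite{kaw} predicts such an embedding.

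\item For all $k$, $r$, $d$ and all $n\geq1$, the derived category of the stack $\Mb_{0,n}(\G,d)$ has a full exceptional collection (Theorem \ref{exc}).
\end{enumerate}

The theorem of \cite{mop,man} is recovered, for all $k$, by applying the first statement to the structure sheaf and taking a leading term (Corollary \ref{str} and Remark \ref{rr}). Since $\G(k,r)\simeq\G(r-k,r)$, the second statement decomposes the category of stable maps to every Grassmannian. Two questions remain open. We do not decide whether some embedding exists when (\ref{hyp}) fails, and the last statement does not cover $n=0$.

In Section \ref{local} we study the rotation action on quasi-maps from $\pp^1$ and the categories attached to it. In Section \ref{moduli} we construct the stacks $Q^\Lambda$ and show that each step of the chain is locally a base change of a power of this model, in any genus. In Section \ref{comparison} we glue the local decompositions and prove the four statements.

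\paragraph{Relation to other works.} Toda \cite{toda} interpolated between the two moduli spaces by $\epsilon$-stable quotients. These are the $Q^\Lambda$ for which $\Lambda$ consists of all partitions up to a given size, so for $k>1$ our walls subdivide his. Wall-crossing for virtual classes was developed by Ciocan-Fontanine and Kim \cite{ck} and proved for all GIT targets by Zhou \cite{zhou}. Zhang and Zhou \cite{zz} proved it for virtual structure sheaves in $K$-theory. These results compare one class on each side. Stacks of strictly semistable quasi-maps on an $\epsilon$-wall appear in \cite{zhou} and are studied by Stephens \cite{ste}.

The closest earlier results concern $k=1$, where the contraction exists. Kern, Mann, Manolache and Picciotto \cite{kmmp} show that it pushes the derived structure sheaf to the derived structure sheaf, so that pull-back is fully faithful. In genus zero, weighted blow-ups between intermediate spaces of maps to projective space were found by Musta\c{t}\u{a} and Musta\c{t}\u{a} \cite{mm}.

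Our main tool is the window theorem of Halpern-Leistner \cite{hl} and Ballard, Favero and Katzarkov \cite{bfk}. The latter authors used it to construct exceptional collections on spaces of weighted pointed rational curves. Light markings are taken from Hassett \cite{has} and from \cite{big}. The fixed loci and weights of the rotation action are those of \cite{bck}. Our local charts follow the factorization principle for spaces of based quasi-maps \cite{ffkm}.

\section{The local model}\label{local}

Categories are stable $\infty$-categories, and functors and fibre products are derived. We use two general facts.

\begin{enumerate}
\item[(F1)] Consider the stacks obtained from quotients of quasi-projective varieties by tori, and from affine derived schemes, by taking fibre products over affine derived schemes. For these stacks, $\Perf$ turns such fibre products into tensor products of categories \cite[Theorem 1.2]{bfn}.
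\item[(F2)] $\Perf$ satisfies smooth descent. If the categories in a diagram have semiorthogonal decompositions which are preserved by the transition functors, then the limits of the components form a semiorthogonal decomposition of the limit. This holds because the decomposition triangles are functorial; see \cite{ae}. In particular, a decomposition preserved by a finite group descends to the quotient stack.
\end{enumerate}

\subsection{Quasi-maps from the projective line}

\begin{notation}
All partitions have at most $k$ parts. For partitions of the same size we write $\lambda\preceq\mu$ if $\lambda$ dominates $\mu$, so that the most balanced partition is the largest. A \emph{down-set} is a subset which contains, with each of its elements, all smaller ones. We denote by $\chi_\lambda$ the number of distinct rearrangements of $(\lambda_1,\dots,\lambda_k)$.
\end{notation}

Fix a splitting $\C^r=E\oplus K$ with $\dim E=k$, and integers $e,j\geq0$ such that $e\geq1$ or $j\geq2$.

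\begin{construction}\label{L}
Let $w$ be the coordinate on $\A^1$. Let $H\simeq\A^{e+j-1}$ be the space of effective divisors of degree $e$ on $\A^1$ together with points $y_1,\dots,y_j$, such that all $e+j$ points have sum zero. Let $L$ be the space of triples
\[
\big(E\otimes\cO_{\A^1}\twoheadrightarrow T,\ \ \xi\in\Ext^1(T,K\otimes\cO),\ \ y\in\A^j\big)
\]
with $T$ of length $e$ and $(\dv T,y)\in H$. Write $h:L\to H$ for the projection.

If we drop the condition on the sum, we get the product of $\A^j$ with a vector bundle over a smooth Quot scheme. Translation identifies this space with $L\times\A^1$. Hence $L$ is smooth and quasi-projective.

Let $S$ be the kernel of $E\otimes\cO_{\pp^1}\to T$. We have $\Ext^1(T,K\otimes\cO)=\Hom(S,K\otimes\cO(-\infty))$, so $\xi$ amounts to a matrix $\phi(w)$ of rational functions which vanishes at $\infty$ and is regular on $S$. Its graph is a quasi-map $S\to\cO^{\oplus r}$. Thus $L$ is the space of quasi-maps of degree $e$ from $\pp^1$ with value $E$ at $\infty$, together with $j$ points of $\A^1$, modulo translation. We let $t\in\C^*$ act on $L$ and $H$ by push-forward along $w\mapsto tw$.
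\end{construction}

\begin{lemma}\label{weights}
\begin{enumerate}
\item The fixed locus of $L$ is a disjoint union of flag varieties $F_\lambda$ of $E$, one for each partition $\lambda$ of $e$. The Euler characteristic of $F_\lambda$ is $\chi_\lambda$.
\item Every point has a limit as $t\to0$. The limit lies in $F_\lambda$ if and only if $S\simeq\bigoplus_a\cO(-\lambda_a)$.
\item A point has a limit as $t\to\infty$ if and only if $h=0$ and $\xi=0$. The limit lies in $F_\lambda$ if and only if $T\simeq\bigoplus_a\cO/w^{\lambda_a}$.
\item The tangent weights of $L$ along $F_\lambda$ have sum $\kappa(\lambda)+j+1$, and at least one of them is positive.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\phi=\psi/f$, where $f$ is the monic equation of $\dv T$. The entries of $\psi$ are polynomials of degree less than $e$. The map $(h,\psi)$ from $L$ to an affine space is proper, and all weights on the target are positive. This proves the statements on the existence of limits, and it shows that $h=\xi=0$ at fixed points.

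A fixed point is therefore a graded submodule $\bigoplus_i w^iE_i\subset E[w]$ of colength $e$, where $E_0\subset E_1\subset\cdots$. We let $F_\lambda$ be the variety of such flags with $\dim E_i=\#\{a:\lambda_a\leq i\}$. The limit as $t\to0$ replaces a submodule of $E[w]$ by the module of its leading terms. This preserves the numbers $h^0(\pp^1,S(i))$, and hence the splitting type. The limit as $t\to\infty$ replaces it by the module of its terms of lowest order. This preserves the numbers $\dim T/w^iT$, and hence the type of $T$.

Consider the fixed point $\bigoplus_aw^{\lambda_a}\C[w]$. The tangent space of $L\times\A^1$ there is
\[
\Hom(S,T)\oplus\Ext^1(T,K\otimes\cO)\oplus\C^j .
\]
The first summand has the weights $\lambda_a-i$ for all $a,b$ and $0\leq i<\lambda_b$. The second has the weights $1,\dots,\lambda_a$ for every $a$, each taken $r-k$ times. The third has weight $1$. Translations account for one weight $1$, and after its removal a positive weight remains. The sum is
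\[
e^2-k\sum_b\binom{\lambda_b}2+(r-k)\sum_a\binom{\lambda_a+1}2+j-1=\kappa(\lambda)+j+1.\qedhere
\]
\end{proof}

\begin{definition}
Let $V$ be a smooth quasi-projective variety with a $\C^*$-action whose fixed locus $F$ is connected. Let $V^0$ and $V^\infty$ be the sets of points which have a limit as $t\to0$ and as $t\to\infty$. If both are closed, we call $\cY=[V/\C^*]$ an \emph{elementary flip}, and we put
\[
\cY^+=[(V\setminus V^\infty)/\C^*],\qquad \cY^-=[(V\setminus V^0)/\C^*].
\]
We denote by $\eta^+$ the sum of the positive tangent weights along $F$, and by $-\eta^-$ the sum of the negative ones.
\end{definition}

\begin{construction}\label{Y}
Let $Y=L\times\A^1$, where the second factor has coordinate $\delta$ and weight $-1$. The map $(\ell,\delta)\mapsto\delta\cdot h(\ell)$ is an invariant morphism $Y\to H$. Let $Y^0_\mu$ and $Y_\mu^\infty$ be the sets of points whose limit at $0$, respectively at $\infty$, lies in $F_\mu\times\{0\}$. Note that $\delta=0$ on $Y^0_\mu$, while $\delta$ is arbitrary on $Y^\infty_\mu$. Semicontinuity of $h^0(S(i))$ and of $\dim T/w^iT$ gives
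\[
\overline{Y^0_\lambda}\subset\bigcup_{\mu\preceq\lambda}Y^0_\mu,\qquad
\overline{Y^\infty_\lambda}\subset\bigcup_{\mu\succeq\lambda}Y^\infty_\mu .
\]
Let $\Lambda^+\subset\Lambda^-$ be down-sets of partitions of $e$ which differ by one element $\lambda$. Then
\begin{equation}\label{V}
V=Y\setminus\Big(\bigcup_{\mu\in\Lambda^+}Y_\mu^0\ \cup\bigcup_{\mu\notin\Lambda^-}Y_\mu^\infty\Big)
\end{equation}
is open and invariant, and its fixed locus is $F_\lambda$. It contains $Y^0_\lambda$ and $Y^\infty_\lambda$ as closed subsets. So $\cY=[V/\C^*]$ is an elementary flip, and Lemma \ref{weights} gives
\begin{equation}\label{eta}
\eta^+-\eta^-=\kappa(\lambda)+j,\qquad \eta^\pm\geq1 .
\end{equation}
\end{construction}

\subsection{Windows}

The \emph{weights} of a perfect complex on an elementary flip are the weights of its derived restriction to $F$. We quote the window theorem in the following form; see \cite[Theorem 2.10 and Amplification 2.11]{hl} and \cite[Section 3]{bfk}.

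\begin{theorem}[Halpern-Leistner; Ballard--Favero--Katzarkov]\label{windows}
Let $\cY$ be an elementary flip, let $\sigma$ be a sign, and put $\eta=\eta^\sigma$. Then $\Perf\cY$ has a semiorthogonal decomposition with components $\cA_\nu$, $\nu\in\Z$, in increasing order for one sign and in decreasing order for the other, with the following properties.
\begin{enumerate}
\item $\cA_0$ consists of the complexes with weights in $[0,\eta-1]$. Restriction is an equivalence $\cA_0\to\Perf\cY^\sigma$.
\item For $\nu>0$ the objects of $\cA_\nu$ have weights in $[\nu-1,\nu+\eta-1]$. Taking the part of weight $\nu+\eta-1$ on $F$ is an equivalence $\cA_\nu\to\Perf F$.
\item For $\nu<0$ the objects of $\cA_\nu$ have weights in $[\nu,\nu+\eta]$. Taking the part of weight $\nu$ on $F$ is an equivalence $\cA_\nu\to\Perf F$.
\end{enumerate}
\end{theorem}

For $\nu\neq0$, the objects of $\cA_\nu$ are obtained from complexes of a single weight on $F$ by pulling back to $\cY\setminus\cY^\sigma$ and pushing forward to $\cY$. Their weights are read off from the Koszul complex.

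A curve can carry several tails, and in positive genus there are obstructions. We therefore need the theorem for products and after base change.

\begin{definition}
A morphism $\fX'\to\fX$ is an \emph{affine base change} if $\fX'=\fX\times_{\Spec R}\Spec R'$ for a morphism of affine derived schemes $\Spec R'\to\Spec R$ and a morphism $\fX\to\Spec R$. A derived stack $\fX$ is \emph{standard} for $\cY$ if it is given with a finite composition of affine base changes
\[
\fX\longrightarrow M\times\cY^s,
\]
where $M$ is a quasi-projective variety and $s\geq0$.
\end{definition}

\begin{notation}\label{C}
Let $\fX$ be standard and let $J\subset\{1,\dots,s\}$. Consider the locus where the factors in $J$ lie in $[F/\C^*]$ and the other factors lie in $\cY^\pm$. Its preimage in $\fX$ has the form $\fX_J^\pm\times(B\C^*)^J$. We write $\fX^\pm=\fX^\pm_\emptyset$.

Let $\sigma=-$ if $\eta^-\leq\eta^+$, and let $\sigma=+$ otherwise. Put $\eta=\eta^\sigma$ and $q=|\eta^+-\eta^-|$. At a geometric point of $\fX$, each factor which lies in $F$ contributes a copy of $\C^*$ to the automorphism group. Let $\cC_i(\fX)\subset\Perf\fX$ consist of the complexes such that, at every geometric point, each weight $(v_a)$ of this torus on the fibre satisfies
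\begin{equation}\label{cond}
0\leq v_a<\eta+q\quad\text{for all }a,\qquad\sum_a\max(0,v_a-\eta+1)\leq i .
\end{equation}
We allow $i=\infty$. For $\nu\in\Z_{\geq0}^s$ with support $J$, let $\rho_\nu:\Perf\fX\to\Perf\fX^\sigma_J$ be the functor which restricts a complex and takes the part of weight $(\nu_a+\eta-1)_{a\in J}$.
\end{notation}

\begin{proposition}\label{product}
Let $\fX$ be standard.
\begin{enumerate}
\item Restriction gives equivalences $\cC_0(\fX)\simeq\Perf\fX^\sigma$ and $\cC_\infty(\fX)\simeq\Perf\fX^{-\sigma}$.
\item For $i\geq1$, the category $\cC_i(\fX)$ has a semiorthogonal decomposition into $\cC_{i-1}(\fX)$ and a category $\cB_i(\fX)$, in an order which depends only on $\sigma$. This decomposition is preserved by affine base change. The functors $\rho_\nu$ give an equivalence
\[
\cB_i(\fX)\simeq\prod_{\nu\in\{0,\dots,q\}^s,\ \sum\nu_a=i}\Perf\fX^\sigma_{\supp\nu}.
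\]
\end{enumerate}
\end{proposition}

\begin{proof}
For $\nu\in\Z^s$ let $\cA_\nu\subset\Perf\fX$ be the thick subcategory generated by the pull-backs of the products $\mathcal{G}\boxtimes\cE_1\boxtimes\dots\boxtimes\cE_s$, with $\mathcal{G}\in\Perf M$ and $\cE_a\in\cA_{\nu_a}$. By (F1) these objects generate $\Perf\fX$, and the complexes of morphisms between them are obtained from those on the factors by tensor products and extension of scalars. This has two consequences.

First, the $\cA_\nu$ form a semiorthogonal decomposition. A nonzero morphism from $\cA_\nu$ to $\cA_{\nu'}$ forces $\nu\leq\nu'$ in every coordinate, or $\nu\geq\nu'$ in every coordinate, according to $\sigma$. Second, the equivalences of Theorem \ref{windows} can be applied in any set of factors. In particular, for $\nu\geq0$ the functor $\rho_\nu$ is an equivalence on $\cA_\nu$. By the bounds on the weights, it vanishes on $\cA_{\nu'}$ for $\nu'\geq0$, unless $\nu'\geq\nu$.

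We claim that $\cC_i(\fX)$ is generated by the $\cA_\nu$ with $\nu\in\{0,\dots,q\}^s$ and $\sum\nu_a\leq i$. These categories satisfy (\ref{cond}). Conversely, let $\cE\in\cC_i(\fX)$. Fix $a$ and group the components of $\cE$ according to the value of $\nu_a$. Suppose that the largest value which occurs is positive. Restrict the $a$-th factor to $F$ and take the part of weight $\nu_a+\eta-1$. This functor kills all the other groups and is an equivalence on the category of this one. A nonzero perfect complex has a nonzero fibre, so this weight occurs in $\cE$, and hence $\nu_a\leq q$. In the same way, a negative smallest value would give a negative weight. So all components of $\cE$ have $\nu\in\{0,\dots,q\}^s$. If $\nu$ is maximal among them, then $\rho_\nu\cE\neq0$, and (\ref{cond}) gives $\sum\nu_a\leq i$. This proves the claim.

For $i=0$ we obtain the first equivalence in (1). The same argument, with the sign $-\sigma$ and with $(\eta,q)$ replaced by $(\eta+q,0)$, gives the second. Distinct vectors $\nu$ with the same sum are incomparable, so their categories are mutually orthogonal. We obtain (2) by letting $\cB_i(\fX)$ be the direct sum of the $\cA_\nu$ with $\nu\in\{0,\dots,q\}^s$ of sum $i$.
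\end{proof}

\section{$\Lambda$-stable quasi-maps}\label{moduli}

\subsection{Construction}

From now on $(g,n)\neq(0,0)$. We call $p_1,\dots,p_n$ the \emph{heavy} markings. We also allow \emph{light} markings $y_i$, indexed by a finite set $A$. They are smooth points distinct from the $p_i$, and they may coincide with each other and with base points. They are needed only for Theorem \ref{exc}, and the reader may take $A=\emptyset$ elsewhere.

\begin{definition}
A \emph{type} is a pair $(\lambda,I)$ consisting of a partition and a subset $I\subset A$. Its \emph{shape} is $(|\lambda|,I)$. Shapes are ordered by $(e,I)\leq(e',I')$ if $e\leq e'$ and $I\subset I'$. We write $(\lambda,I)\preceq(\mu,J)$ if the first shape is strictly smaller than the second, or if the shapes are equal and $\lambda\preceq\mu$.

A smooth point $x$ of a quasi-map has type $(\lambda,I)$ if the torsion of $\cO^{\oplus r}/S$ at $x$ is $\bigoplus_a\cO/\mathfrak{m}_x^{\lambda_a}$ and $I$ is the set of light markings at $x$.

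A \emph{tail} is a smooth rational component with exactly one node and no heavy marking. It has type $(\lambda,I)$ if $S$ restricts to $\bigoplus_a\cO(-\lambda_a)$ on it and $I$ is the set of its light markings. The shape of any subcurve consists of its degree and its set of light markings.
\end{definition}

\begin{definition}
A \emph{stability condition} is a down-set $\Lambda$ of types which contains $(\emptyset,\emptyset)$ and every $(\emptyset,\{i\})$. If $(g,n)=(0,1)$, we also require that it contain no type of shape $(d,A)$.

For stability conditions $\Lambda\subset\Lambda'$, let $Q(\Lambda,\Lambda')$ be the stack of quasi-maps such that
\begin{enumerate}
\item[(S1)] each component on which $\omega_C(\sum p_i)$ has degree at most $0$ has positive degree or carries a light marking;
\item[(S2)] no tail has its type in $\Lambda$;
\item[(S3)] every smooth point has its type in $\Lambda'$.
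\end{enumerate}
We write $Q^\Lambda=Q^\Lambda_{g,n|A}(d)$ for $Q(\Lambda,\Lambda)$.
\end{definition}

For $A=\emptyset$, the smallest $\Lambda$ gives $\Mb_{g,n}(\G,d)$. If moreover $2g-2+n\geq0$, the set of all partitions of size at most $d$ gives $\Qb_{g,n}(\G,d)$.

\begin{remark}\label{tree}
Assume (S1). Consider a reducible rational subcurve without heavy markings which meets the rest of the curve in one point. It contains a tail of strictly smaller shape. Otherwise one tail would carry all of its degree and light markings. By (S1) this would be its only tail, so the adjacent component would have two nodes and would violate (S1).
\end{remark}

\begin{lemma}\label{open}
The stack $Q(\Lambda,\Lambda')$ is open in the stack of quasi-maps.
\end{lemma}

\begin{proof}
The conditions are constructible, and (S1) is the usual open stability condition for weighted curves. Consider a specialization of quasi-maps satisfying (S1).

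Under specialization the shape of a point can only grow. If the shape stays the same, the type can only grow, by semicontinuity of the length of $(\cO^{\oplus r}/S)\otimes\cO/\mathfrak m_x^i$. So the failure of (S3) specializes.

A tail specializes either to a tail of smaller or equal type, or to a subcurve as in Remark \ref{tree}. In both cases the failure of (S2) specializes.
\end{proof}

These stacks therefore inherit a derived structure. We will not need to know whether the intermediate stacks $Q^\Lambda$ are proper.

\begin{notation}\label{wallnot}
Let $\Gamma$ be a finite group acting, not necessarily faithfully, on the set of heavy markings and on $A$. A \emph{wall} is a pair $\Lambda^+\subset\Lambda^-$ of $\Gamma$-invariant stability conditions whose difference is a single orbit $\{(\lambda,I):I\in\mathcal I\}$. Put $e=|\lambda|$ and $j=|I|$. Then $e\geq1$ or $j\geq2$. We have open immersions
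\[
Q^+=Q^{\Lambda^+}\ \subset\ \fQ=Q(\Lambda^+,\Lambda^-)\ \supset\ Q^{\Lambda^-}=Q^- .
\]
We call the shapes $(e,I)$ with $I\in\mathcal I$ \emph{critical}. A type whose shape is strictly below a critical shape lies in $\Lambda^+$. A type whose shape is strictly above a critical shape does not lie in $\Lambda^-$.

Let $\cY$ be the elementary flip of Construction \ref{Y} for the down-sets $\{\mu:|\mu|=e,\ (\mu,I)\in\Lambda^\pm\}$. It does not depend on $I\in\mathcal I$.
\end{notation}

\begin{construction}\label{glue}
Let $\F_\lambda\to\G$ be the bundle of flags in the tautological subbundle with fibre $F_\lambda$. By Lemma \ref{weights}, a point of $\F_\lambda$ gives a $\C^*$-invariant quasi-map from $\pp^1$ which is constant away from $0$. Place the light markings of some $I\in\mathcal I$ at $0$. A tail of this form, attached at $\infty$, will be called \emph{special}. Its rotations $w\mapsto tw$ are automorphisms of the whole quasi-map.

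For a sequence $\mathbf I=(I_1,\dots,I_m)$ of pairwise disjoint members of $\mathcal I$, put
\[
Q^\pm_{\mathbf I}=Q^{\Lambda^\pm}_{g,n+m|A\setminus\bigcup I_a}(d-me),\qquad
Z^\pm_{\mathbf I}=Q^\pm_{\mathbf I}\times_{\G^m}\F_\lambda^m .
\]
If $j=0$, there is exactly one such sequence for each $m$. Attaching special tails at the last $m$ heavy markings gives a morphism $Z^\pm_{\mathbf I}\times(B\C^*)^m\to\fQ$.
\end{construction}

\subsection{Properties}

We keep the wall of Notation \ref{wallnot}, and first construct a base over which we can localize.

\begin{construction}\label{contr}
Consider the smooth stack of marked curves with a bundle $S$ such that $S^\vee$ has non-negative degree on each component, (S1) holds, and no tail has shape strictly below a critical shape. By Remark \ref{tree}, a tail of critical shape stays irreducible under specialization. Hence these tails sweep out a Cartier divisor $\mathcal D$ in the universal curve $C$.

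They are contracted by a morphism $p:C\to\hat C$ with $Rp_*\cO=\cO$. Locally one obtains $p$ by adding markings on the other components and stabilizing. The line bundle $(\det S^\vee)(e\mathcal D)$ has degree zero on the contracted tails, so it is the pull-back of a line bundle $\hat{\mathcal L}$ on $\hat C$.

The Pl\"ucker coordinates of a quasi-map give sections of $\hat{\mathcal L}$. We obtain a $\Gamma$-equivariant morphism of derived stacks
\[
\fQ\longrightarrow P,
\]
where $P$ is the stack of all quasi-maps to $\pp(\wedge^k\C^r)$ with heavy and light markings. A contracted tail becomes a base point of length $e$.

The morphism $c$ of the introduction is defined in the same way on all quasi-maps satisfying (S1). One contracts every unmarked rational subcurve attached at a single node, and twists by the divisor which it sweeps out, multiplied by its degree (compare \cite{mop,kmmp}).
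\end{construction}

A subscript $U$ will denote base change along $U\to P$.

\begin{proposition}\label{chart}
The image of $\fQ$ in $P$ is covered by smooth morphisms $U\to P$ from affine derived schemes with the following properties.
\begin{enumerate}
\item The stack $\fX=\fQ_U$ is standard for $\cY$, with $s$ factors, and $Q^\pm_U=\fX^\pm$.
\item The special tails of a point of $\fX$ correspond to its factors which lie in $F_\lambda$. Their rotations are the corresponding copies of $\C^*$.
\item For each $m$, the morphisms of Construction \ref{glue} identify $\coprod_{\mathbf I}(Z^\pm_{\mathbf I})_U$ with the disjoint union of the stacks $\fX^\pm_{\operatorname{im}\iota}$ over all injections $\iota:\{1,\dots,m\}\to\{1,\dots,s\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1. A divisor on the curve.} Consider marked curves with an effective divisor of degree $d$ which avoids the nodes and the heavy markings. Define the shapes of points and of subcurves by means of this divisor. Let $\fD$ be the smooth stack of those which satisfy (S1), have no tail of shape strictly below a critical shape, and have no point of shape strictly above one. Let $\hat\fD\subset\fD$ be the open locus without tails of critical shape.

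As in Construction \ref{contr} there is a contraction $\fD\to\hat\fD$. The curves over a given $\hat C$ are obtained by attaching tails at an arbitrary set of its points of critical shape. (For $(g,n)=(0,1)$ this uses that $(d,A)$ is not critical.)

Fix a point of $\fQ$ and choose a general splitting $\C^r=E\oplus K$. The Pl\"ucker coordinate $\det(S\to E\otimes\cO)$ cuts out a divisor $\hat\Delta$ on $\hat C$. By Kleiman's transversality theorem, $\hat\Delta$ is the sum of the base divisor and of a reduced divisor which avoids the base points, the nodes and all markings. So $(\hat C,\hat\Delta)$ lies in $\hat\fD$. This condition defines an open substack $P^\circ\subset P$. The morphism $P^\circ\to\hat\fD$ is affine, since the other Pl\"ucker coordinates are arbitrary sections of $\cO(\hat\Delta)$.

Over $P^\circ$ the chosen coordinate does not vanish at the node of a contracted tail, for otherwise the image of the tail would have shape strictly above a critical shape. Hence $S\to E\otimes\cO_C$ is injective. Its cokernel $T$ has length $d$, and $(C,\dv T)$ is a point of $\fD$ over $(\hat C,\hat\Delta)$.

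\smallskip
\emph{Step 2. The chart.} Let $x_1,\dots,x_s$ be the points of critical shape on our fixed $(\hat C,\hat\Delta)$. Take a smooth chart of the stack of prestable curves which carries a relative coordinate $z_a$ near each $x_a$. Over it take the space of divisors and light markings. Let $W$ be a small affine \'etale neighbourhood of our point in this space.

Over $W$, the divisor and the light markings split into disjoint \emph{clusters} $\Sigma_0,\Sigma_1,\dots,\Sigma_s$, where $\Sigma_a$ specializes to $x_a$ for $a\geq1$. After shrinking $W$ we may assume the following.
\begin{itemize}
\item No point of $\Sigma_0$ has critical shape.
\item For $a\geq1$, the cluster $\Sigma_a$ lies on a single component in each fibre.
\item On a neighbourhood of $\Sigma_a$ the map $z_a$ to $\A^1\times W$ is \'etale, and it is an isomorphism over the image of $\Sigma_a$.
\item There is a section $o$ of the smooth locus of $\hat C$ which avoids the clusters, and the bundle with fibres $H^1(\hat C,\cO(-o))$ is trivial.
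\end{itemize}
Subtract from $z_a$ its mean value on $\Sigma_a$. The images of the clusters then define a smooth morphism $W\to H^s$. We put $U=P^\circ\times_{\hat\fD}W$.

\smallskip
\emph{Step 3. The curves.} Let $H\times\A^1\to H$ be the map $(h,\delta)\mapsto\delta\cdot h$. We claim that
\begin{equation}\label{curves}
\fD\times_{\hat\fD}W\simeq W\times_{H^s}[(H\times\A^1)/\C^*]^s .
\end{equation}
The left side is smooth. On it, let $\delta_a$ be a local equation of the boundary divisor along which $\Sigma_a$ lies on a contracted tail. Near the node the family is $uv=\delta_a$, and the tails form the divisor $u=0$. The function $z_a$ vanishes on the tails and is a coordinate on the other branch, so near the node it is $u$ times a unit.

It follows that $w_a=z_a/\delta_a$ is an affine coordinate on the tail, with its pole at the node. Thus $(p,w_a)$ identifies $C$, over a neighbourhood of $\Sigma_a$, with the hypersurface $z_a=\delta_aw_a$ in $\hat C\times\pp^1$. Indeed it is a fibrewise isomorphism of flat families. In the coordinate $w_a$ the cluster is a point $h_a\in H$, and in the coordinate $z_a$ it is $\delta_a\cdot h_a$. Changing $\delta_a$ by a unit changes $(h_a,\delta_a)$ by the action of $\C^*$.

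This defines a morphism from the left side of (\ref{curves}) to the right side. Its inverse modifies $\hat C$ by the equations $z_a=\delta_aw_a$ and places the clusters at $h_a$. Note that $w_a$ is \'etale near the cluster on $C$, being a base change of $z_a$, and is an isomorphism over the image of the cluster.

\smallskip
\emph{Step 4. The sheaves.} Over (\ref{curves}), consider the stack $\mathfrak L$ of quotients $E\otimes\cO_C\twoheadrightarrow T$ with the given divisor, together with a class $\xi\in\Ext^1(T,K\otimes\cO_C)$. These data split as a product over the clusters, and each factor depends only on an \'etale neighbourhood of its cluster. Using the coordinates $w_a$ we get
\[
\mathfrak L\simeq M\times_{H^s}[Y/\C^*]^s,
\]
where $M\to W$ is the factor belonging to $\Sigma_0$. The variety $M$ is quasi-projective and is smooth over $H^s$.

A quasi-map consists of maps $S\to E\otimes\cO$ and $S\to K\otimes\cO$. For a fixed curve, the first datum has tangent complex $R\Hom(S,T)=\Hom(S,T)$. So its derived moduli space is the smooth Quot scheme. For the second datum, evaluation at $o$ splits off the constant maps:
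\[
R\Hom(S,K\otimes\cO)=\Hom(E,K)\oplus R\Hom(S,K\otimes\cO(-o)).
\]
By the sequence $0\to S\to E\otimes\cO\to T\to0$, the last summand is the two-term complex of vector bundles
\[
\Ext^1(T,K\otimes\cO)\longrightarrow\Hom(E,K)\otimes H^1(C,\cO(-o)).
\]
Since $Rp_*\cO=\cO$, the target is a trivial bundle of rank $gk(r-k)$. Consequently $\fQ_U$ is open in the product of the affine space $\Hom(E,K)$ with the derived zero locus of $gk(r-k)$ global functions on $\mathfrak L$.

Each of these operations is an affine base change: the fibre product over $H^s$, the zero locus of global functions, and the product with an affine space.

\smallskip
\emph{Step 5. Stability.} It remains to impose (S2) and (S3). The saturation of $S$ in $\cO^{\oplus r}$ consists of the sections of $E\otimes\cO$ on which the rational map $E\otimes\cO\dashrightarrow K\otimes\cO$ is regular. So the type of a point depends only on $T$, $\xi$ and the light markings there.

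A point of the $a$-th cluster, $a\geq1$, has a type of shape strictly below critical, unless $h_a=0$ and $\xi$ vanishes on the cluster. In that case its partition is the type of $T$. By Lemma \ref{weights}, (S3) for this cluster says that the $a$-th factor avoids $Y_\mu^\infty$ for $(\mu,I)\notin\Lambda^-$. Likewise, (S2) for the $a$-th contracted tail says that it avoids $Y^0_\mu$ for $(\mu,I)\in\Lambda^+$.

Any other tail which meets one of these clusters has shape strictly above a critical shape, and imposes no condition. The remaining conditions involve only $M$, and they are open by the proof of Lemma \ref{open}. Replace $M$ by the resulting open subset. Then $\fQ_U$ is the full preimage of $M\times\cY^s$, so it is standard. The same discussion gives $Q^\pm_U=\fX^\pm$. This proves (1).

\smallskip
\emph{Step 6. Special tails.} The derived locus $\delta_a=0$ parametrizes quasi-maps on a curve glued from a tail and a remaining part. It is therefore open in a fibre product over $\G$ of the two corresponding stacks of quasi-maps, base changed to $U$. Over the big cell $\Hom(E,K)\subset\G$, the stack for the tail is $\Hom(E,K)\times[L/\C^*]$. The map to the $a$-th factor is the projection to $[L/\C^*]$. Restricting to $F_\lambda\subset L$ we obtain exactly Construction \ref{glue}.

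An ordered choice of $m$ contracted tails determines an injection into the set of clusters. Conditions (S1)--(S3) on the remaining part do not change when the $m$ nodes are regarded as heavy markings. This proves (2) and (3).
\end{proof}

\section{Comparison of derived categories}\label{comparison}

\subsection{Crossing one wall}

\begin{theorem}\label{wall}
Consider a wall as in Notation \ref{wallnot}. Let $\sigma=-$ if $\kappa(\lambda)+j\geq0$ and $\sigma=+$ otherwise, and put $q=|\kappa(\lambda)+j|$. Then there is a semiorthogonal decomposition
\[
\Perf[Q^{-\sigma}/\Gamma]=\big\langle\,\Perf[Q^\sigma_{\mathbf I}/\Gamma_{\mathbf I,\mathbf b}]\,\big\rangle .
\]
It has one component for each $m\geq0$ and each orbit of $\Gamma\times\fS_m$ on the set of pairs $(\mathbf I,\mathbf b)$. Here $\mathbf I$ is a sequence of $m$ pairwise disjoint members of $\mathcal I$, $\mathbf b\in\{1,\dots,q\chi_\lambda\}^m$, and $\Gamma_{\mathbf I,\mathbf b}$ is the stabilizer of the pair.

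Let $\cE$ be a perfect complex on $[\fQ/\Gamma]$ on whose fibres the rotations of special tails act trivially. The embedding of the component $\Perf[Q^\sigma/\Gamma]$ with $m=0$ sends $\cO$ to $\cO$ and commutes with tensoring by the restrictions of $\cE$. The restriction maps on $R\Gamma(\cE)$ to both sides are isomorphisms.
\end{theorem}

\begin{proof}
By (\ref{eta}), $\sigma$ and $q$ agree with those of Notation \ref{C}. Define $\cC_i\subset\Perf[\fQ/\Gamma]$ by imposing (\ref{cond}) on the rotations of the special tails at every geometric point. The number of special tails is bounded, so $\cC_i=\cC_\infty$ for large $i$.

Consider all affine derived schemes $U\to[P/\Gamma]$ which factor through a chart of Proposition \ref{chart}. They form a covering sieve of an open substack containing the image of $[\fQ/\Gamma]$. For each of them $\fQ_U$ is standard, and the conclusions of that proposition hold.

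By Proposition \ref{chart}(2), the categories $\cC_i(\fQ_U)$ do not depend on the chart, and their limit is $\cC_i$. The category $\cB_i(\fQ_U)$ is the orthogonal of $\cC_{i-1}(\fQ_U)$ in $\cC_i(\fQ_U)$ on a fixed side, so it does not depend on the chart either. Let $\cB_i$ be the limit of these categories. Proposition \ref{product} and (F2) show that restriction gives equivalences
\[
\cC_0\simeq\Perf[Q^\sigma/\Gamma],\qquad\cC_\infty\simeq\Perf[Q^{-\sigma}/\Gamma],
\]
and that $\cC_\infty$ has a semiorthogonal decomposition with components $\cC_0,\cB_1,\cB_2,\dots$. Tensoring by $\cE$ preserves every $\cC_i$. Since $\eta\geq1$, both $\cO$ and $\cE$ lie in $\cC_0$. This proves the last paragraph of the theorem.

We now identify $\cB_i$. Let $Z_{m,i}$ be the disjoint union of the stacks $Z^\sigma_{\mathbf I}$ over all pairs $(\mathbf I,\nu)$, where $\mathbf I$ has length $m$ and $\nu\in\{1,\dots,q\}^m$ has sum $i$. Pull back along the morphisms of Construction \ref{glue} and take the part of weight $(\nu_a+\eta-1)_a$. This defines a functor
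\begin{equation}\label{Bi}
\cB_i\longrightarrow\prod_{m\geq1}\Perf[Z_{m,i}/(\Gamma\times\fS_m)] .
\end{equation}
Over $U$, the group $\fS_m$ permutes the injections $\iota$ of Proposition \ref{chart}(3) freely. An orbit of pairs $(\iota,\nu)$ is the same as an element of $\{0,\dots,q\}^s$ with sum $i$ and with $m$ nonzero entries. So over $U$ the functor (\ref{Bi}) is the equivalence of Proposition \ref{product}(2). By descent it is an equivalence.

Finally, the flag bundle $\F_\lambda\to\G$ has a relative full exceptional collection of $\chi_\lambda$ vector bundles \cite{kap,orl}. Their exterior products decompose $\Perf Z^\sigma_{\mathbf I}$ into copies of $\Perf Q_{\mathbf I}^\sigma$ indexed by $\{1,\dots,\chi_\lambda\}^m$. Copies whose indices have the same sum are mutually orthogonal, and the group permutes them. So the decomposition of $\Perf Z_{m,i}$ according to this sum descends to the quotient by (F2). Each of its components splits as a product over orbits, and an orbit contributes the equivariant category for its stabilizer. Combining $\nu$ and the index of the copy into the vector $\mathbf b$ gives the theorem.
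\end{proof}

\subsection{From stable maps to stable quotients}

In this subsection $A=\emptyset$, $2g-2+n\geq0$ and $d\geq1$. List the nonempty partitions of size at most $d$ in an order which refines the order on types. The initial segments, together with the empty partition, are stability conditions. They form a chain of walls from $\Mb_{g,n}(\G,d)$ to $\Qb_{g,n}(\G,d)$.

\begin{lemma}\label{positive}
If $2k\leq r+2$, then $\kappa(\lambda)+j\geq0$ whenever $|\lambda|\geq1$ or $j\geq2$. In general, (\ref{hyp}) holds if and only if $\kappa(\lambda)\geq0$ for all $\lambda$ with $1\leq|\lambda|\leq d$.
\end{lemma}

\begin{proof}
Let $e=|\lambda|$. We have $0\leq\sum_a\binom{\lambda_a}2\leq\binom e2$. If $r-2k\geq-2$, this gives $\kappa(\lambda)\geq(r-k+1)e-2$, which proves the first assertion.

For the partition with one part we have $2\kappa((e))=(r-2k+2)e^2+re-4$, so (\ref{hyp}) says that $\kappa((d))\geq0$. If $2k>r+2$, this partition minimizes $\kappa$ among those of size $e$. Moreover $\kappa((e))$ is then concave in $e$, and $\kappa((1))=r-k-1\geq0$. The second assertion follows.
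\end{proof}

\begin{theorem}\label{final}
Assume (\ref{hyp}); for instance, let $2k\leq r+2$. Put
\[
N_e=k(r-k+1)\binom{e+k}{k+1}-2\binom{e+k-1}{k-1}.
\]
For a family $\mathbf m=(m_{e,b})$ of non-negative integers, indexed by $1\leq e\leq d$ and $1\leq b\leq N_e$, write
\[
|\mathbf m|=\sum m_{e,b},\qquad\|\mathbf m\|=\sum e\,m_{e,b},\qquad\fS_{\mathbf m}=\prod\fS_{m_{e,b}} .
\]
Then there is a semiorthogonal decomposition
\[
\Perf\Mb_{g,n}(\G,d)=\Big\langle\,\Perf\big[\,\Qb_{g,n+|\mathbf m|}(\G,d-\|\mathbf m\|)\,/\,\fS_{\mathbf m}\big]\ :\ \|\mathbf m\|\leq d\,\Big\rangle,
\]
where $\fS_{\mathbf m}$ permutes the last $|\mathbf m|$ markings. The embedding $\Phi$ of the component with $\mathbf m=0$ satisfies $\Phi(\cO)\simeq\cO$ and commutes with tensoring by $c^*\mathcal V$ for $\mathcal V\in\Perf B$.
\end{theorem}

\begin{proof}
By Lemma \ref{positive}, $\sigma=-$ at every wall of the chain. Since $j=0$, an orbit in Theorem \ref{wall} is given by a multiplicity $m_b$ for each of the $\kappa(\lambda)\chi_\lambda$ values of $b$. Its stabilizer is $\Gamma\times\prod_b\fS_{m_b}$.

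Apply that theorem at the first wall with $\Gamma$ trivial. Then apply it at the second wall to each of the resulting components, with $\Gamma$ the corresponding stabilizer, and continue in this way. At the end we have the stated decomposition, with $N_e=\sum_{|\lambda|=e}\chi_\lambda\kappa(\lambda)$.

This number is the sum of (\ref{kappa}) over all vectors in $\Z_{\geq0}^k$ with sum $e$. There are $\binom{e+k-1}{k-1}$ such vectors, and the sum of $\binom{\lambda_1}2$ over them is $\binom{e+k-1}{k+1}$. Hence
\begin{align*}
N_e&=\binom{e+k-1}{k-1}\Big(e^2+(r-k)e+(r-2k)\frac{e(e-1)}{k+1}-2\Big)\\
&=\binom{e+k-1}{k-1}\Big((r-k+1)\frac{e(e+k)}{k+1}-2\Big),
\end{align*}
which is the stated value.

The morphism $c$ is defined on every $\fQ$ in the chain. Points of $B$ have finite automorphism groups, so rotations act trivially on the fibres of $c^*\mathcal V$. The last assertion now follows from Theorem \ref{wall}.
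\end{proof}

\begin{example}
For $\G=\G(2,4)$ we have $N_1=2$ and $N_2=18$. In degree two the stacks which occur are $\Qb_{g,n}(\G,2)$ once, $\Qb_{g,n+1}(\G,1)$ twice, $\Qb_{g,n+1}(\G,0)$ eighteen times, $\Qb_{g,n+2}(\G,0)$ once, and $[\Qb_{g,n+2}(\G,0)/\fS_2]$ twice.
\end{example}

The structure sheaf crosses a wall of either sign, so the next statement needs no hypothesis on $k$.

\begin{corollary}\label{str}
For all $0<k<r$ we have $Rc_*\cO_{\Mb_{g,n}(\G,d)}\simeq Rc_*\cO_{\Qb_{g,n}(\G,d)}$ on $B$.
\end{corollary}

\begin{proof}
At each wall, Theorem \ref{wall} shows that the maps $Rc_*\cO_{\fQ}\to Rc_*\cO_{Q^\pm}$ become isomorphisms after applying $R\Hom(\mathcal V,-)$, for any $\mathcal V\in\Perf B$. Perfect complexes generate the quasi-coherent derived category of the separated Deligne--Mumford stack $B$.
\end{proof}

\begin{remark}\label{rr}
Let us explain how this contains the known comparisons. Euler characteristics give the equality of $K$-theoretic invariants. For cycles, apply the virtual Riemann--Roch theorem \cite{toen,ton} to $Rc_*\cO$, and take the part on the untwisted sector of $B$. The identity automorphism contributes the push-forward of the virtual class, plus cycles of smaller dimension. For stable quotients $c$ is representable, and there is nothing else.

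For stable maps $f:C\to\G$, the other terms come from nontrivial automorphisms supported on the contracted subcurves. Such an automorphism acts trivially on $H^1(C,f^*T_\G)$, because $T_\G$ is globally generated. It acts nontrivially on the space of smoothings of the nodes. Its sector therefore has smaller virtual dimension. Thus the leading term of Corollary \ref{str} is the equality of the two virtual classes on $B$, which gives the equality of invariants in \cite{mop,man}.
\end{remark}

\subsection{Genus zero}

In genus zero all our stacks are smooth, and $\Perf$ is the bounded derived category of coherent sheaves. Let $n\geq2$ and $d\geq1$. The stacks $\Mb=\Mb_{0,n}(\G,d)$ and $\Qb=\Qb_{0,n}(\G,d)$ are birational. We write $K_{\Mb}\geq K_{\Qb}$ if the difference of their canonical divisors is effective on a common resolution. Kawamata's conjecture \cite{kaw} predicts an embedding of derived categories in this case.

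\begin{proposition}\label{sharp}
If $K_{\Mb}\geq K_{\Qb}$, then (\ref{hyp}) holds, and so $\Perf\Qb$ embeds in $\Perf\Mb$.
\end{proposition}

\begin{proof}
Suppose that $\kappa(\lambda)<0$ with $1\leq|\lambda|\leq d$. Then $|\lambda|\geq2$. Consider the wall of $\lambda$, and a quasi-map with smooth domain whose only base point has type $\lambda$. The chart of Proposition \ref{chart} around it has $s=1$. Since $g=0$, it has the form $M'\times_H\cY$ with $M'$ smooth over $H$.

Let $R=\C[[\pi]][u,v]/(uv-\pi)$, with the action $t\cdot(u,v)=(tu,t^{-1}v)$ on $\Spec R$. Take $x\in F_\lambda$ and a general vector $\tau_i$ of weight $i$ in $T_xY$ for each $i\neq0$. By Luna's slice theorem, the equivariant map
\[
\Spec R\to T_xY,\qquad(u,v)\mapsto\sum_{i>0}(u^i\tau_i+v^i\tau_{-i}),
\]
lifts to $Y$. Since $M'\to H$ is smooth, we get a morphism $[\Spec R/\C^*]\to\fQ$ passing through the given point of $M'$.

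The open sets $u\neq0$ and $v\neq0$ are two arcs with the same generic point. The closed point of the second arc has $\delta\neq0$, so this arc lies in $\Qb$. The closed point of the first has a general tail of type $\lambda$. Since $r>k$, a general map $\bigoplus\cO(-\lambda_a)\to\cO^{\oplus r}$ on $\pp^1$ has no base points. So the first arc lies in $\Mb$.

By (\ref{eta}), the pull-back of the canonical bundle of $\fQ$ has a generator $\omega$ which transforms like $u^{\kappa(\lambda)}$. The invariant generators on the two arcs are $u^{-\kappa(\lambda)}\omega$ and $v^{\kappa(\lambda)}\omega=\pi^{\kappa(\lambda)}u^{-\kappa(\lambda)}\omega$. Hence $K_{\Mb}-K_{\Qb}$ has order $\kappa(\lambda)<0$ along the arc, and it is not effective. Lemma \ref{positive} and Theorem \ref{final} complete the proof.
\end{proof}

\begin{theorem}\label{exc}
For all $0<k<r$, $d\geq0$ and $n\geq1$, the derived category of the stack $\Mb_{0,n}(\G(k,r),d)$ has a full exceptional collection. If $2k\leq r+2$ and $n\geq2$, so does that of $\Qb_{0,n}(\G(k,r),d)$.
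\end{theorem}

\begin{proof}
Since $\G(k,r)\simeq\G(r-k,r)$, we may assume $2k\leq r+2$. We prove that
\[
\Perf[Q^\Lambda_{0,n|A}(d)/\Gamma]
\]
has a full exceptional collection whenever $n\geq1$ and $\Gamma$ fixes $p_1$ and preserves $\Lambda$. We argue by induction on $rd+n+|A|$. We may assume that the stack is nonempty.

First regard $p_2,\dots,p_n$ as light markings, and add to $\Lambda$ only the types $(\emptyset,\{i\})$ of these new markings. The stack does not change: (S3) keeps the new markings away from the base points and from all other markings, and (S2) excludes a tail which carries nothing but one of them. So we may assume that $n=1$.

Let $\Lambda_{\max}$ be the set of all types of shape strictly below $(d,A)$. We pass from $\Lambda$ to $\Lambda_{\max}$ by adding one orbit of minimal missing types at a time. By Lemma \ref{positive}, $\sigma=-$ at each of these walls. For a component with $m\geq1$ in Theorem \ref{wall}, the quantity $rd+n+|A|$ drops by $m(re+j-1)>0$, and the stabilizer still fixes $p_1$. These components have full exceptional collections by induction. So we may assume that $\Lambda=\Lambda_{\max}$.

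The domain is now irreducible. Indeed, a tail would have shape $(d,A)$, and the adjacent component would then violate (S1). Let $V$ be the space of quasi-maps of degree $d$ from $\pp^1$ without a base point at $\infty$, together with light markings in $\A^1$, modulo translation. Evaluation at $\infty$ makes $V$ a $GL_r$-homogeneous fibre bundle over $\G$. Its fibre is the variety $L$ for $(e,j)=(d,|A|)$. So $V$ is smooth and quasi-projective. By Lemma \ref{weights} its fixed components are the flag varieties $\F_\lambda$ with $|\lambda|=d$, and $\Gamma$ acts trivially on them.

For a down-set $D$ of partitions of $d$, put
\[
V_D=V\setminus\Big(\bigcup_{\mu\in D}V^0_\mu\ \cup\bigcup_{\mu\notin D}V_\mu^\infty\Big),
\]
with notation as in (\ref{V}). Then $[V_\emptyset/\C^*]=Q^{\Lambda_{\max}}_{0,1|A}(d)$, while $V_D$ is empty when $D$ contains every partition of $d$.

As in Construction \ref{Y}, adding one partition $\lambda$ to $D$ passes from the side $+$ to the side $-$ of an elementary flip. Here $\eta^+-\eta^-=\kappa(\lambda)+|A|+1>0$. We apply Proposition \ref{product} to this flip itself, with $s=1$, and descend to the quotient by $\Gamma$ using (F2). It follows that $\Perf[V_\emptyset/(\C^*\times\Gamma)]$ has a semiorthogonal decomposition into copies of the categories $\Perf(\F_\lambda\times B\Gamma)$. Each of these has a full exceptional collection, formed by Kapranov's bundles \cite{kap} tensored with the irreducible representations of $\Gamma$.
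\end{proof}

\end{document}
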